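\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\rest}{\restriction}
\newcommand{\cat}{{}^\frown}
\newcommand{\p}{\mathcal{P}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbU}{\mathbb{U}}
\newcommand{\bbX}{\mathbb{X}}
\newcommand{\bbY}{\mathbb{Y}}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\Inc}{Inc}
\DeclareMathOperator{\Add}{Add}
\DeclareMathOperator{\Col}{Col}

\title{Violating SCH with generic extenders}
\author{Claude}
\date{Autonomous unpublished manuscript}

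\begin{document}

\begin{abstract}
We show that suitable generic embeddings at the $\aleph_n$'s are enough to force $2^{\aleph_\omega}>\aleph_{\omega+1}$ without adding bounded subsets of $\aleph_\omega$. As a consequence, SCH can fail at $\aleph_\omega$ while the tree property holds at every $\aleph_n$ for $n\geq 2$. It can also fail there while every $\aleph_{n+1}$ carries a normal dense ideal.
\end{abstract}

\maketitle

\section{Introduction}

We say that the Singular Cardinals Hypothesis (SCH) fails at $\aleph_\omega$ when $\aleph_\omega$ is a strong limit and $2^{\aleph_\omega}>\aleph_{\omega+1}$. Magidor \cite{magidor} proved this consistent by singularizing a large cardinal and collapsing cardinals between the points of the Prikry sequence. The interleaved collapses used in his construction and its descendants largely dictate the combinatorics of the $\aleph_n$'s, and it has been difficult to combine them with principles that need a delicate forcing of their own.

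One such principle is the tree property. Cummings and Foreman \cite{CF} obtained it at all $\aleph_n$, $2\leq n<\omega$, with $\aleph_\omega$ a strong limit, and Neeman \cite{neeman} added $\aleph_{\omega+1}$. By Specker's theorem, the tree property at $\aleph_{\omega+2}$ requires $2^{\aleph_\omega}>\aleph_{\omega+1}$. This raises the question of whether the tree property at all the $\aleph_n$'s is compatible with the failure of SCH at $\aleph_\omega$. Friedman and Honzik \cite{FH} gave a partial answer, obtaining it at $\aleph_{2n}$ for $0<n<\omega$. The longer intervals of Unger \cite{unger} and of Cummings, Hayut, Magidor, Neeman, Sinapova and Unger \cite{long} are obtained in models where $\aleph_\omega$ is not a strong limit.

Another example comes from generic large cardinals. Starting with a huge cardinal, Eskew and Hayut \cite{EH} produced a model of the following statement, in which $\calB$ denotes Boolean completion:
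\begin{equation}\tag{$*$}
\parbox{0.85\linewidth}{For each $n<\omega$, there is a normal ideal $I_n$ on $\omega_{n+1}$ such that $\p(\omega_{n+1})/I_n\cong\calB(\Col(\omega_n,\omega_{n+1}))$.}
\end{equation}
In connection with these ideals, they ask whether SCH holds at $\aleph_\omega$ \cite[Section 8]{EH}.

We answer both questions by doing all of the collapsing first. The traces of the large cardinals that survive at the $\aleph_n$'s turn out to be enough to raise $2^{\aleph_\omega}$ afterwards.

Write $\Inc(d,\mu)$ for the set of strictly increasing functions from a set of ordinals $d$ into $\mu$. A poset is $\rho$-closed if descending sequences of length ${<}\rho$ have lower bounds. Suppose $\omega<\rho\leq\mu<\theta$ are cardinals, $\rho$ and $\theta$ are regular, and $|\alpha|^{<\rho}<\theta$ for all $\alpha<\theta$. A \emph{generic $(\rho,\theta)$-extender on $\mu$} consists of a $\rho$-closed, $\theta$-c.c.\ poset $\bbR$ and $\bbR$-names $\dot U_a$, for $a\in\Inc(\gamma,\theta)$ and $\gamma<\rho$, such that the following are forced:
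\begin{enumerate}[(E1)]
\item $\dot U_a$ is an ultrafilter on $\p(\Inc(\gamma,\mu))^V$, and it contains a piece of every partition of $\Inc(\gamma,\mu)$ in $V$ into fewer than $\rho$ sets.
\item If $e\in\Inc(\gamma',\gamma)$, then $A\in\dot U_{a\circ e}$ if and only if $\{\nu:\nu\circ e\in A\}\in\dot U_a$.
\end{enumerate}

\begin{theorem}\label{main}
Let $\kappa$ be a strong limit cardinal of cofinality $\omega$ with $2^\kappa=\kappa^+$. Suppose that for all $\sigma<\kappa$ and $k<\omega$, some $\mu<\kappa$ carries a generic $(\rho,\theta)$-extender with $\rho>\sigma$ and $\theta>\beth_k(\mu)$. Then there is a poset that preserves cardinals, adds no bounded subsets of $\kappa$, and forces $2^\kappa\geq\kappa^{++}$.
\end{theorem}

The design of the poset is that of Gitik's short extenders forcing \cite{gitik1,gitik2}, which grew out of the work of Gitik and Magidor \cite{GM}. In particular, the assignment functions, the good ordinals, and the identification of conditions with similar types are due to Gitik. Prikry-type forcings built from ideals with closed dense sets, rather than measures, have been used for other purposes, for instance by Jakob and Poveda \cite{JP}. The difficulty here is the $\kappa^{++}$-c.c., since different generators of a generic extender need not yield the same ultrafilter. We handle this by making a condition of $\bbR$ part of each type, and then using the chain condition of $\bbR$ to duplicate types.

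\begin{corollary}\label{cor}
\leavevmode
\begin{enumerate}[(a)]
\item If there are infinitely many extendible cardinals, then in some forcing extension, $\aleph_\omega$ is a strong limit, $2^{\aleph_\omega}=\aleph_{\omega+2}$, and $\aleph_n$ has the tree property for $2\leq n<\omega$.
\item If $(*)$ holds, then in some forcing extension, $(*)$ still holds, $\aleph_\omega$ is a strong limit, and $2^{\aleph_\omega}=\aleph_{\omega+2}$.
\end{enumerate}
\end{corollary}

No claim is made in (a) about the tree property at $\aleph_{\omega+1}$ or $\aleph_{\omega+2}$.

\section{The poset and its properties}

We begin with a single generic $(\rho,\theta)$-extender on $\mu$, with poset $\bbR$. A \emph{pair} is an object $t=(a,r)$, where $r\in\bbR$ and $a\in\Inc(d,\theta)$ for some set of ordinals $d$ of size ${<}\rho$. We put $(a',r')\leq(a,r)$ when $a'\supseteq a$ and $r'\leq r$. Notions defined for pairs whose domain is an ordinal are transferred to all pairs by identifying $d$ with its ordertype. Let
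$$F(a,r)=\{A\subseteq\Inc(d,\mu): r\Vdash A\in\dot U_a\}.$$
The following are immediate from (E1) and (E2):
\begin{enumerate}[(F1)]
\item $F(t)$ is a proper $\rho$-complete filter.
\item If $t'\leq t$ have domains $d'\supseteq d$ and $A\in F(t)$, then $\{\nu\in\Inc(d',\mu):\nu\rest d\in A\}\in F(t')$.
\item If $A\in F(a,r)$ is split into fewer than $\rho$ pieces, then one of them is in $F(a,r')$ for some $r'\leq r$.
\end{enumerate}

By recursion on $k<\omega$, we define a set $\Gamma_k\subseteq\theta$ and the \emph{$k$-type} of each pair $t=(a,r)$ with domain an ordinal $\gamma$. Let $\Gamma_0=\theta$ and $\tp_0(t)=(\gamma,F(t))$. Let $\Gamma_{k+1}$ be the set of $\xi\in\Gamma_k$ with the following property:
\begin{quote}
Whenever $(a,r)$ is a pair and $a(i)=\xi$, there is a pair $(b,s)$ of the same $k$-type such that $b\rest i=a\rest i$, $\ran b\subseteq\xi$, and $s$ is compatible with $r$.
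\end{quote}
Then let $\tp_{k+1}(t)$ consist of $\tp_k(t)$, the set $\{i<\gamma:a(i)\in\Gamma_{k+1}\}$, and the set
$$\{(e,\tp_k(a',r')): (a',r')\text{ is a pair with ordinal domain},\ a'\circ e=a,\ r'\leq r\}.$$
So the $k$-type of a pair determines its filter, its $k'$-type for $k'\leq k$, and which of its values lie in $\Gamma_{k'}$ for $k'\leq k$. The last component gives:
\begin{enumerate}[(F4)]
\item Suppose $t,u$ have the same domain and the same $(k+1)$-type. If $t'\leq t$, then there is $u'\leq u$ with the same domain and the same $k$-type as $t'$.
\end{enumerate}
Since $|\Inc(\gamma,\mu)|\leq 2^\mu$, an induction shows that there are at most $\beth_{k+3}(\mu)$ many $k$-types.

\begin{lemma}\label{good}
If $\beth_{k+3}(\mu)<\theta$, then there is a club in $\theta$ whose points of cofinality $\rho$ all belong to $\Gamma_{k+1}$.
\end{lemma}

\begin{proof}
By induction, there is such a club for $\Gamma_k$. Given $i<\rho$, $h\in\Inc(i,\theta)$, and a $k$-type $\tau$, let $Z(h,\tau)$ be the set of $s\in\bbR$ for which there is $b$ with $b\rest i=h$ and $\tp_k(b,s)=\tau$. Take an antichain that is maximal among those contained in $Z(h,\tau)$, and choose a witness $b$ for each of its members. By the $\theta$-c.c., the ranges of these witnesses are all contained in some $\beta(h,\tau)<\theta$.

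For each $\alpha<\theta$, fewer than $\theta$ many $(h,\tau)$ have $\ran h\subseteq\alpha$. Hence there are club-many $\xi$ such that $\beta(h,\tau)<\xi$ whenever $h$ is bounded below $\xi$. Let $\xi\in\Gamma_k$ be such a point of cofinality $\rho$, and let $(a,r)$ be a pair of $k$-type $\tau$ with $a(i)=\xi$. Then $h=a\rest i$ is bounded below $\xi$, and $r\in Z(h,\tau)$. So $r$ is compatible with some $s$ in the chosen antichain, and $s$ together with its witness is as required.
\end{proof}

Now assume the hypotheses of Theorem~\ref{main}, and let $\lambda=\kappa^{++}$. Recursively choose generic $(\rho_n,\theta_n)$-extenders on cardinals $\mu_n<\kappa$ so that
$$\sup_n\rho_n=\kappa,\qquad \beth_2(\mu_n)<\rho_{n+1},\qquad \beth_{n+3}(\mu_n)<\theta_n.$$
We refer to the pairs of the $n^{\text{th}}$ extender as $n$-pairs, and to its sets $\Gamma_k$ as $\Gamma^n_k$. By Lemma~\ref{good}, $\Gamma^n_n$ is unbounded in $\theta_n$.

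A condition $p\in\bbP$ consists of a \emph{length} $\ell=\ell(p)<\omega$, functions $f_n$ for $n<\omega$, and triples $(a_n,r_n,A_n)$ for $n\geq\ell$, where:
\begin{enumerate}[(C1)]
\item $f_n$ is a partial function from $\lambda$ to $\mu_n$ of size at most $\kappa$.
\item $t_n=(a_n,r_n)$ is an $n$-pair whose domain $d_n$ is a subset of $\lambda\setminus\dom f_n$, and $A_n\in F(t_n)$.
\item $d_n\subseteq d_{n+1}$ for $n\geq\ell$.
\item For all $\alpha\in\bigcup_n d_n$ and $k<\omega$, $a_n(\alpha)\in\Gamma^n_k$ for all large enough $n$.
\end{enumerate}
Superscripts indicate the condition to which a component belongs. The \emph{support} of $p$ is the union of all the sets $d_n$ and $\dom f_n$. We write $q\leq^* p$ when:
\begin{enumerate}[(O1)]
\item $\ell(q)=\ell(p)$, and $f^q_n\supseteq f^p_n$ for all $n$.
\item $t^q_n\leq t^p_n$ for $n\geq\ell(p)$.
\item $\nu\rest d^p_n\in A^p_n$ for $n\geq\ell(p)$ and $\nu\in A^q_n$.
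\end{enumerate}
For $m\geq\ell(p)$, let $S_m(p)=\prod_{\ell(p)\leq n<m}A^p_n$. If $\vec\nu\in S_m(p)$, then $p\cat\vec\nu$ is the condition of length $m$ obtained by discarding the triples below $m$ and replacing $f_n$ by $f_n\cup\nu_n$ for $\ell(p)\leq n<m$. Put $q\leq p$ when $q\leq^*p\cat\vec\nu$ for some $\vec\nu$. This relation is transitive by (O3).

Note that $|S_m(p)|<\rho_m$. Also, $\{p\cat\vec\nu:\vec\nu\in S_m(p)\}$ is predense below $p$, because every condition has extensions of arbitrarily large length.

\begin{lemma}\label{closure}
Let $\la p^\xi:\xi<\gamma\ra$ be $\leq^*$-descending, where $\gamma<\kappa$ is a limit ordinal. Suppose that for each $n\geq\ell(p^0)$, either $\gamma<\rho_n$ or the $n^{\text{th}}$ triple is eventually constant. Then the sequence has a $\leq^*$-lower bound that retains every eventually constant triple, and in which $a_n=\bigcup_\xi a_n^{p^\xi}$ for all $n\geq\ell(p^0)$.
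\end{lemma}

\begin{proof}
Take unions of the $f_n$'s and of the $a_n$'s. If the $n^{\text{th}}$ triple does not stabilize, let $r_n$ be a lower bound of the $r_n^{p^\xi}$, and let $A_n$ be the set of $\nu\in\Inc(d_n,\mu_n)$ such that $\nu\rest d_n^{p^\xi}\in A_n^{p^\xi}$ for all $\xi$. Then $A_n\in F(a_n,r_n)$ by (F1) and (F2). Clause (C4) holds because each $\alpha\in\bigcup_n d_n$ already appears in some $p^\xi$, and by (C3) for $p^\xi$, the values $a_n(\alpha)$ are fixed there for all large $n$. The other clauses are clear.
\end{proof}

\begin{lemma}\label{homog}
If $c:S_m(p)\to 2$, then there is $q\leq^*p$, with $a_n^q=a_n^p$ for all $n\geq\ell(p)$, such that $c$ is constant on $S_m(q)$.
\end{lemma}

\begin{proof}
We use induction on $m$, the case $m=\ell(p)$ being trivial. Suppose $m=n+1>\ell(p)$. Each $\nu\in A_n$ induces a coloring $\vec\nu\mapsto c(\vec\nu\cat\nu)$ of $S_n(p)$, and there are $2^{|S_n(p)|}<\rho_n$ such colorings. Using (F3), strengthen $r_n$ and shrink $A_n$ so that all $\nu\in A_n$ induce the same one. Then apply the induction hypothesis to that coloring.
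\end{proof}

\begin{lemma}\label{prikry}
If $D\subseteq\bbP$ is dense and open and $p\in\bbP$, then there are $q\leq^*p$ and $m\geq\ell(p)$ such that $q\cat\vec\nu\in D$ for all $\vec\nu\in S_m(q)$.
\end{lemma}

\begin{proof}
Let $\ell=\ell(p)$. We first find $p^*\leq^*p$ such that for every $\vec\nu$, if some $v\leq^*p^*\cat\vec\nu$ is in $D$, then so is $p^*\cat\vec\nu$.

The construction has a round for each $m\geq\ell$. During round $m$, the triples below $m$ are not changed, so the set $S_m$ of the current condition stays fixed. We run through its elements one at a time. Suppose we have reached $\vec\nu$, and the current condition is $u$. If there is no $v\leq^*u\cat\vec\nu$ in $D$, do nothing. Otherwise pick such a $v$, and define $u'$ as follows:
\begin{itemize}
\item At coordinates $n<\ell$ and $n\geq m$, $u'$ agrees with $v$.
\item For $\ell\leq n<m$, $u'$ has the same triple as $u$, and $f_n^{u'}=f_n^v\rest(\lambda\setminus d_n^u)$.
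\end{itemize}
Then $u'$ is a condition, $u'\leq^*u$, and $u'\cat\vec\nu=v$. Continue with $u'$. Since $|S_m|<\rho_m$, Lemma~\ref{closure} takes us through the limit steps of the round. The $n^{\text{th}}$ triple is constant after round $n$, so the same lemma gives a lower bound $p^*$ at the end that retains these triples. Each $\vec\nu\in S_m(p^*)$ was considered in round $m$, and $D$ is open, so $p^*$ is as desired.

Next, apply Lemma~\ref{homog} successively for $m=\ell,\ell+1,\dots$ to the coloring that records whether $p^*\cat\vec\nu\in D$. Let $q$ be a lower bound given by Lemma~\ref{closure}. Pick $v\leq q$ in $D$, and say $v\leq^*q\cat\vec\nu$ with $\vec\nu\in S_m(q)$. Then $p^*\cat\vec\nu\in D$. By homogeneity, the same holds for all members of $S_m(q)$, and the conclusion follows because $D$ is open.
\end{proof}

\begin{lemma}\label{preserve}
$(\bbP,\leq)$ adds no bounded subsets of $\kappa$ and preserves $\kappa^+$.
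\end{lemma}

\begin{proof}
Let $\dot z$ be a name for an ordinal, and apply Lemma~\ref{prikry} to the set of conditions deciding $\dot z$. This gives a $\leq^*$-extension of any given condition that forces $\dot z$ into a ground model set of size ${<}\kappa$. If $\dot z$ is forced to be $0$ or $1$, then by Lemma~\ref{homog} a further $\leq^*$-extension decides it.

Given $\sigma<\kappa$, any condition extends to some $p$ with $\rho_{\ell(p)}>\sigma$. By Lemma~\ref{closure}, we can treat $\sigma$-many names one after another below $p$. So no subsets of $\sigma$ are added, and every function from $\sigma$ to $\kappa^+$ is bounded. As $\kappa$ is singular, $\kappa^+$ is preserved.
\end{proof}

To preserve $\lambda$, we pass to a coarser order. Write $p\sim q$ when $p$ and $q$ have the same length, the same $f_n$, $d_n$ and $A_n$ at all coordinates, and for each $k$, $\tp_k(t_n^p)=\tp_k(t_n^q)$ for all large enough $n$. This is an equivalence relation. Put $q\preceq p$ when there is $m<\omega$ such that every $q'\leq q$ of length at least $m$ is equivalent to some $p'\leq p$. Since equivalent conditions have the same length, $\preceq$ is transitive, and clearly $q\leq p$ implies $q\preceq p$.

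\begin{lemma}\label{proj}
If $p\sim q$, then $q\preceq p$. The identity map is a projection from $(\bbP,\leq)$ to $(\bbP,\preceq)$.
\end{lemma}

\begin{proof}
Suppose $p\sim q$. Choose $m\geq\ell(p)$ and numbers $k_n\to\infty$ such that $t_n^p$ and $t_n^q$ have the same $(k_n+1)$-type for $n\geq m$. Let $q'\leq q$ have length at least $m$. For $n\geq\ell(q')$, (F4) gives a pair $u_n\leq t_n^p$ with the same domain and $k_n$-type as $t_n^{q'}$.

Let $p'$ be the result of replacing each $t_n^{q'}$ by $u_n$ in $q'$. It satisfies (C2) because $F(u_n)=F(t_n^{q'})$. It satisfies (C4) because $k_n\to\infty$ and $k_n$-types record membership in $\Gamma^n_k$ for $k\leq k_n$. We have $p'\sim q'$, and $p'\leq p$ because $p$ and $q$ share their $f_n$, $d_n$ and $A_n$.

For the second claim, suppose $q\preceq p$. Take $q'\leq q$ long enough that $q'\sim p'$ for some $p'\leq p$. By the first claim, $p'\preceq q'\preceq q$.
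\end{proof}

\begin{lemma}\label{cc}
$(\bbP,\preceq)$ is $\lambda$-c.c.
\end{lemma}

\begin{proof}
Let $\lambda$-many conditions be given. Since $2^\kappa=\kappa^+$, we may assume that their supports form a $\Delta$-system whose root $R$ is an initial segment of each, and whose remaining parts lie one above another. There are at most $2^\kappa$ possibilities for the length of a condition, the copy of its $f_n$, $d_n$, $A_n$ on the ordertype of its support, and the sequence of types $\tp_n(t_n)$. So we can find $p,q$ in the family, of the same length $\ell$, such that:
\begin{enumerate}[(i)]
\item Outside of $R$, the support of $p$ lies below that of $q$.
\item There is an order isomorphism $\pi$ from the support of $p$ to that of $q$, which fixes $R$ and carries $f_n^p,d_n^p,A_n^p$ to $f_n^q,d_n^q,A_n^q$.
\item $\tp_n(t_n^p)=\tp_n(t_n^q)$ for $n\geq\ell$.
\end{enumerate}

Suppose first that $\bigcup_n d_n^q\not\subseteq R$, and let $\beta$ be the least element of $\bigcup_n d_n^q\setminus R$. By (C3) and (C4), there are $m\geq\ell$ and numbers $k_n\leq n$ tending to infinity such that $\beta\in d_n^q$ and $a_n^q(\beta)\in\Gamma^n_{k_n+1}$ for $n\geq m$. For such $n$, the definition of $\Gamma^n_{k_n+1}$ gives a pair $(b_n,s_n)$ with the same domain and $k_n$-type as $t_n^q$, such that
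$$b_n\rest R=a_n^q\rest R,\qquad \ran b_n\subseteq a_n^q(\beta),\qquad s_n\text{ is compatible with }r_n^q.$$
If instead $\bigcup_n d_n^q\subseteq R$, take $m=\ell$, $k_n=n$, and $(b_n,s_n)=t_n^q$.

Choose $\vec\nu\in S_m(p)$, and let $\vec\nu'\in S_m(q)$ be its copy under $\pi$. Let $q'=q\cat\vec\nu'$. Let $p'$ be obtained from $p\cat\vec\nu$ by replacing $t_n^p$ with $(b_n\circ\pi,s_n)$ for $n\geq m$. By (iii), the new pair has the same $k_n$-type as the old one. So as in Lemma~\ref{proj}, $p'$ is a condition and $p'\sim p\cat\vec\nu$.

We now amalgamate $p'$ and $q'$. For all $n$, let $f_n=f_n^{p'}\cup f_n^{q'}$. For $n\geq m$, let $a_n=(b_n\circ\pi)\cup a_n^q$, and choose $r_n\leq s_n,r_n^q$. By (ii), $f_n$ is a function, and for $n\geq m$ its domain is disjoint from $d_n=d_n^p\cup d_n^q$. By (i) and the choice of $b_n$, $a_n$ is an increasing function. Let
$$A_n=\{\nu\in\Inc(d_n,\mu_n):\nu\rest d_n^p\in A_n^p\text{ and }\nu\rest d_n^q\in A_n^q\},$$
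which is in $F(a_n,r_n)$ by (F1) and (F2). Clauses (C3) and (C4) are inherited from $p'$ and $q'$. This defines a condition $u\leq^*p',q'$, and $u\preceq p,q$ by Lemma~\ref{proj}.
\end{proof}

We can now finish the proof of Theorem~\ref{main}. Let $G$ be generic for $(\bbP,\leq)$, and let $H=\{p:\exists q\in G\ (q\preceq p)\}$. By Lemma~\ref{proj}, $H$ is generic for $(\bbP,\preceq)$. By Lemmas~\ref{preserve} and~\ref{cc}, $V[H]$ has the same cardinals and the same bounded subsets of $\kappa$ as $V$, and $\lambda$ is regular there.

Every member of $H$ has a $\leq$-extension that is equivalent to a member of $G$. Therefore the objects
$$f_n^*=\bigcup_{p\in G}f_n^p\qquad\text{and}\qquad B=\bigcup_{p\in G}\ \bigcup_{n\geq\ell(p)}d_n^p$$
are unchanged if we replace $G$ by $H$, and so they can be defined in $V[H]$.

The set $B$ is unbounded in $\lambda$. Indeed, given $p$ and an ordinal $\alpha<\lambda$ above its support, we can add $\alpha$ to every $d_n$, let $a_n(\alpha)$ be a point of $\Gamma^n_n$ above $\ran a_n^p$, and pull back $A_n^p$ using (F2).

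If $\alpha<\beta$ are in $B$, then some $p\in G$ has $\alpha,\beta\in d_n^p$ for all large $n$. The members of $A_n^p$ are increasing functions, so $f_n^*(\alpha)<f_n^*(\beta)$ for all large $n$. Thus the partial functions $n\mapsto f_n^*(\alpha)$, for $\alpha\in B$, are $\lambda$-many distinct subsets of $\omega\times\kappa$ in $V[H]$. As $G$ may be chosen to contain any given condition, $(\bbP,\preceq)$ is the poset required by Theorem~\ref{main}.

\section{Consequences for ideals and trees}

We turn to Corollary~\ref{cor}. The tree property at the $\aleph_n$'s, the statement $(*)$, and the statement that $\aleph_\omega$ is a strong limit are all preserved by forcing that adds no bounded subsets of $\aleph_\omega$. If $2^{\aleph_\omega}\geq\aleph_{\omega+2}$, then $\Col(\aleph_{\omega+2},2^{\aleph_\omega})$ turns this into an equality and adds no subsets of $\aleph_{\omega+1}$. So in each case it is enough to check that, in the relevant model, $\aleph_\omega$ is a strong limit and the generic extenders called for by Theorem~\ref{main} exist. Then either SCH already fails at $\aleph_\omega$, or the theorem applies.

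For part (b), we compose generic ultrapowers, a familiar way of combining ideals on consecutive cardinals (see \cite{foreman,EH}).

\begin{prop}\label{dense}
Assume $(*)$. Then GCH holds below $\aleph_\omega$, and for all $m,k\geq1$, there is a generic $(\omega_m,\omega_{m+k+1})$-extender on $\omega_{m+1}$.
\end{prop}

\begin{proof}
Suppose $n\geq1$ and $\la x_\xi:\xi<\omega_{n+1}\ra$ lists distinct subsets of $\omega_{n-1}$. Let $U$ be a generic ultrafilter for $I_n$. The set $x=\{i:\{\xi:i\in x_\xi\}\in U\}$ is in $V$, by the closure of $\Col(\omega_n,\omega_{n+1})$. Since $U$ is $\omega_{n+1}$-complete for sequences in $V$, we get $\{\xi:x_\xi=x\}\in U$, which is absurd. Thus GCH holds below $\aleph_\omega$.

We show by induction on $k\geq1$, for all $m\geq1$, that some $\omega_m$-closed poset of size at most $\omega_{m+k}$ adds an elementary $j:V\to M$ such that:
\begin{enumerate}[(i)]
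\item $M$ is transitive and contains all ${<}\omega_m$-sequences of ordinals from $V$.
\item $j$ has critical point $\omega_{m+1}$, and $j(\omega_{m+1})=\omega_{m+k+1}^V$.
\end{enumerate}

For $k=1$, use $\Col(\omega_m,\omega_{m+1})$. It has size $\omega_{m+1}$, so $I_m$ is saturated. The generic ultrapower is therefore well-founded, is closed under $\omega_m$-sequences from the extension, and sends $\omega_{m+1}$ to $\omega_{m+2}^V$ (see \cite{foreman}).

For the successor step, let $\bbR$ and $i:V\to N$ be given by the induction hypothesis for $m+1$ and $k$. The poset $\Col(\omega_m,\omega_{m+1})$ is fixed by $i$. Forcing with it and applying the case $k=1$ in $N$, we get $i':N\to M$ with critical point $\omega_{m+1}$ and
$$i'(\omega_{m+1})=\omega_{m+2}^N=\omega_{m+k+2}^V.$$
So $\bbR\times\Col(\omega_m,\omega_{m+1})$ and $j=i'\circ i$ work for $m$ and $k+1$.

Given such a $j$, let $U_a=\{A\in V: A\subseteq\Inc(\gamma,\omega_{m+1})\text{ and }a\in j(A)\}$ for $\gamma<\omega_m$ and $a\in\Inc(\gamma,\omega_{m+k+1})$. Then (E1) and (E2) follow from (i) and (ii). The poset is $\omega_{m+k+1}$-c.c.\ because of its size, and the required cardinal arithmetic follows from GCH.
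\end{proof}

Since $\beth_k(\omega_{m+1})=\omega_{m+k+1}$ and $m,k$ are arbitrary, this proves part (b).

For part (a), we use the model of Cummings and Foreman. Let $\la\kappa_n:n<\omega\ra$ be an increasing sequence of supercompact cardinals with Laver functions $L_n$. The model $W$ is obtained by an iteration $\la\dot\bbQ_n:n<\omega\ra$ with an inverse limit at the end. Let $W_n$ be the extension by the first $n$ stages. A poset is \emph{canonically $\tau$-directed closed} if its directed subsets of size ${<}\tau$ have greatest lower bounds.

For $n\geq2$, let $\bbP_n=\Add(\kappa_{n-2},\kappa_n)^{W_{n-1}}$. The conditions of $\bbQ_n\in W_n$ are triples $(p,q,f)$, where $p\in\bbP_n$, and $q,f$ are partial functions on $\kappa_n$ with domains of size at most $\kappa_{n-2}$, such that:
\begin{itemize}
\item Each $\alpha\in\dom q$ is a successor, and $q(\alpha)$ is a $\bbP_n\rest\alpha$-name for a condition in $\Add(\kappa_{n-1},1)$.
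\item Each $\alpha\in\dom f$ is a limit such that $L_n(\alpha)$, as interpreted in $W_n$, is a $\bbQ_n\rest\alpha$-name for a canonically $\kappa_{n-1}$-directed closed poset, and $f(\alpha)$ names a condition in that poset.
\end{itemize}
The coordinates are ordered as in an iteration. We quote the following from \cite[Sections 3 and 4]{CF}, with $n\geq2$ in (CF2) and (CF3).
\begin{enumerate}[(CF1)]
\item In $W$, each $\kappa_n$ is $\aleph_{n+2}$ and has the tree property, and $\aleph_\omega$ is a strong limit.
\item In $W_n$, $\bbQ_n\subseteq V_{\kappa_n}$ is $\kappa_n$-c.c. If $\alpha$ is eligible for $\dom f$, then the map $(p,q,f)\mapsto((p,q,f)\rest\alpha,f(\alpha))$ projects $\bbQ_n$ to $(\bbQ_n\rest\alpha)*L_n(\alpha)$.
\item In $W_n$, the suborder $\bbU_n$ of conditions with $p=\emptyset$ is canonically $\kappa_{n-1}$-directed closed, and $(p,(\emptyset,q,f))\mapsto(p,q,f)$ projects $\bbP_n\times\bbU_n$ to $\bbQ_n$.
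\item Every $\kappa_n$-sequence of ordinals in $W$ belongs to $W_{n+2}[g_{n+2}]$, where $g_{n+2}$ is the $\bbP_{n+2}$-generic added by $\bbQ_{n+2}$.
\end{enumerate}

We take each $\kappa_n$ to be extendible, and each $L_n$ to be a Laver function for extendibility, which exists by \cite{corazza} (see also \cite{tsap}). This means that for every set $x$ and all large enough $\eta$, there is an elementary $j:V_\eta\to V_\zeta$ with critical point $\kappa_n$, $j(\kappa_n)>\eta$, and $j(L_n)(\kappa_n)=x$. Passing to derived measures shows that $L_n$ is also a Laver function in the usual sense.

The lifting in the next proof follows the one in \cite{CF}. The differences are that the image of $\kappa_n$ is inaccessible in $V$, and that we build a partial generic for the most closed factor instead of forcing with it. Together these yield the chain condition.

\begin{prop}\label{CFext}
In $W$, for each $n\geq4$, there is a generic $(\kappa_{n-3},\theta)$-extender on $\kappa_n$ for some inaccessible $\theta>\aleph_\omega$.
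\end{prop}

\begin{proof}
Let $\rho=\kappa_{n-3}$, $\mu=\kappa_n$, $\bbQ=\bbQ_n$, and let $\dot\bbC\in W_n$ be a $\bbQ$-name for $\bbU_{n+1}\times\bbP_{n+2}$. This poset is canonically $\mu$-directed closed in $W_{n+1}$. By (CF4), all ${<}\rho$-sequences of ordinals in $W$ lie in $W_{n-1}$.

In $V$, take a large $\eta=\beth_\eta$ of cofinality above $\sup_k\kappa_k$, so that the whole iteration is in $V_\eta$. Choose $j:V_\eta\to V_\zeta$ with critical point $\mu$, such that $\theta=j(\mu)>\eta$ and $j(L_n)(\mu)$ is a name for $\dot\bbC$. Then $\theta$ is inaccessible in $V$ and in $W$. The first $n$ stages of the iteration have size ${<}\mu$, so $j$ extends to an embedding between the corresponding rank initial segments of $W_n$.

In $W_n$, consider the maps
$$\bbX=j(\bbQ)\times j(\bbP_{n+1})\ \longrightarrow\ (\bbQ*\dot\bbC)\times\bbP_{n+1}\ \longrightarrow\ \bbQ*(\dot\bbQ_{n+1}\times\dot\bbP_{n+2})=\bbY.$$
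On $j(\bbQ)$, the first map is the projection from (CF2) at $\alpha=\mu$. On the Cohen poset $j(\bbP_{n+1})=\Add(\kappa_{n-1},j(\kappa_{n+1}))^{W_n}$, it restricts a condition to the columns in $j[\kappa_{n+1}]$ and reindexes by $j^{-1}$. The second map is induced by (CF3) for $n+1$. Both are projections. Let $\pi$ be their composition.

Let $H\in W$ be the $\bbY$-generic filter given by the iteration, so that $W_n[H]=W_{n+2}[g_{n+2}]$. Define $\bbR=\{x\in\bbX:\pi(x)\in H\}$.

We check that $\bbR$ is $\rho$-closed in $W$. In each of the displayed posets, a descending sequence of length ${<}\rho$ has a greatest lower bound, which is computed coordinatewise. One takes unions in the Cohen coordinates, and names for greatest lower bounds in the others. The two maps only restrict and regroup coordinates, so they preserve these bounds. A descending sequence $\la x_\xi:\xi<\gamma\ra$ in $\bbR$ with $\gamma<\rho$ belongs to $W_n$, and so has a greatest lower bound $x\in\bbX$. By genericity and the closure of $\bbY$, some member of $H$ is below every $\pi(x_\xi)$. Thus $\pi(x)\in H$, and $x\in\bbR$.

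Next, $j(\bbQ)$ is $\theta$-c.c.\ in $W_n$ by elementarity, and $j(\bbP_{n+1})$ is $\theta$-Knaster by the $\Delta$-system lemma. So $\bbX$ is $\theta$-c.c., and hence $\bbR$ is $\theta$-c.c.\ in $W_n[H]$. It remains so in $W$, which is an extension of $W_n[H]$ by a forcing of size ${<}\theta$.

It remains to define the ultrafilters. Forcing with $\bbR$ over $W$ gives a filter $\hat G\times\hat g$ that is $\bbX$-generic over $W_n$ and projects to $H$. The first map above yields a filter $g\times K$ that is generic for $\bbP_{n+1}\times\bbC$ over $W_{n+1}$, with
$$K\in W_n[\hat G],\qquad j[g]\subseteq\hat g,\qquad W_n[H]\subseteq W_{n+1}[g\times K].$$
Since $j$ fixes $\bbQ$ pointwise, it extends to an embedding of $V_\eta^{W_{n+1}}$ into $V_\zeta^{W_n[\hat G]}$, and this embedding belongs to $W_n[\hat G]$.

Work in $W_n[\hat G]$. There, $\theta$ is regular, $j(\bbC)$ is $\theta$-directed closed, and $j(\bbP_{n+1})$ is $\theta$-c.c. The directed set $j[K]$ has size ${<}\theta$, so it has a lower bound $c_0$. By the usual proof of Easton's lemma, for each $j(\bbP_{n+1})\times j(\bbC)$-name $\dot z$ for an ordinal, there are densely many $c\in j(\bbC)$ such that
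$$\{p\in j(\bbP_{n+1}):(p,c)\text{ decides }\dot z\}$$
is dense.

We apply this to the names $j(\dot h)(a)$, where $\gamma<\rho$, $a\in\Inc(\gamma,\theta)^{W_n}$, and $\dot h\in V_\eta^{W_{n+1}}$ is a $\bbP_{n+1}\times\bbC$-name for a function from $\Inc(\gamma,\mu)^{W_n}$ to $\rho$. There are $\theta$-many such names. So we can build a descending sequence $\la c_\xi:\xi<\theta\ra$, starting with $c_0$, that meets all of the corresponding dense sets. Let $\Phi$ be the filter generated by $\hat g\times\{c_\xi:\xi<\theta\}$. Then $\Phi$ includes $j[g\times K]$ and decides every $j(\dot h)(a)$.

Suppose $h:\Inc(\gamma,\mu)\to\rho$ is in $W$. The set $\Inc(\gamma,\mu)$ is the same in $W$ as in $W_n$, where it has size $\mu$. By (CF4), $h=\dot h^{g\times K}$ for some $\dot h$ as above. Let $[h]_a$ be the value that $\Phi$ assigns to $j(\dot h)(a)$. Each true statement about finitely many such functions is forced by a condition in $g\times K$, whose image under $j$ lies in $\Phi$. It follows that $[h]_a$ does not depend on the choice of name, and that:
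\begin{itemize}
\item If $\ran h\subseteq\sigma<\rho$, then $[h]_a<\sigma$.
\item If $w:\rho^2\to\rho$ is in $W_n$ and $h_3(\nu)=w(h_1(\nu),h_2(\nu))$ for all $\nu$, then $[h_3]_a=w([h_1]_a,[h_2]_a)$.
\item If $e\in\Inc(\gamma',\gamma)$ and $h_2(\nu)=h_1(\nu\circ e)$ for all $\nu$, then $[h_2]_a=[h_1]_{a\circ e}$.
\end{itemize}
Here we use that $j$ fixes $\sigma$, $w$ and $e$. Let $U_a$ be the set of those $A\subseteq\Inc(\gamma,\mu)$ in $W$ whose characteristic function $\chi_A$ satisfies $[\chi_A]_a=1$. The first two items give (E1), and the third gives (E2). The whole construction takes place in the extension of $W$ by $\bbR$, so we may choose $\bbR$-names $\dot U_a$ for these ultrafilters.
\end{proof}

Together with (CF1) and Theorem~\ref{main}, Proposition~\ref{CFext} proves part (a) of Corollary~\ref{cor}.

\end{document}
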